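\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newcommand{\problem}[1]{\textsf{#1}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{openproblem}{Open Problem}[section]

\title{Subset Sum in Time $2^{n/2}$ and Space $2^{0.18n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy
\maketitle

\begin{abstract}
Schroeppel and Shamir showed that space $O^*(2^{0.25n})$ is enough to solve Subset Sum for $n$ integers within the meet-in-the-middle time $O^*(2^{0.5n})$. The space exponent was lowered to $0.249999$ by Nederlof and W\k{e}grzycki, to $0.246$ by Belova, Chukhin, Kulikov, and Mihajlin, and to $0.199$ in a recent preprint of OpenAI.

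We give a Monte Carlo algorithm that solves every instance in time $O^*(2^{0.5n})$ and space $O^*(2^{0.18n})$. It rests on two observations. First, by the Sauer--Shelah lemma, a set with many different subset sums contains a large subset all of whose subset sums are different, and such a subset can be found quickly. This supplies the representation technique with a perfect mixer in the worst case. Second, a partial solution is cheaper to split if it is first written as a sparse deviation from a word of a covering code.
\end{abstract}

\tableofcontents

\section{Overview}

\problem{Subset Sum} asks, for integers $w_1,\dotsc,w_n$ and a target~$t$, whether $\sum_i w_ix_i=t$ for some $x\in\{0,1\}^n$. This paper is about the memory needed to answer this question, in the worst case, in time $O^*(2^{n/2})$. We work on a random access machine and assume that the input numbers have $n^{O(1)}$ bits. The notation $O^*(\cdot)$ suppresses factors polynomial in~$n$. Random bits that are read more than once are charged to the space.

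\subsection{Known Results}

\subsubsection{Time Complexity}

The meet-in-the-middle algorithm of Horowitz and Sahni~\cite{HS74} takes time and space $O^*(2^{n/2})$. For random instances, smaller exponents come from the representation technique of Howgrave-Graham and Joux~\cite{HGJ10}, which Becker, Coron, and Joux~\cite{BCJ11} extended to vectors with negative entries. In the worst case, only polynomial savings were known~\cite{CJRS23} until 2026. In that year, Li and Ye~\cite{LY26} lowered the exponent by a small constant, and a preprint of OpenAI~\cite{OAI-time} obtained time $O(2^{0.49n})$, with no separate bound on the space.

\subsubsection{Space Complexity}

The following space bounds are known for worst-case algorithms with running time $O^*(2^{n/2})$.
\begin{center}
\begin{tabular}{ll}
\hline
Algorithm & Space\\
\hline
Schroeppel and Shamir~\cite{SS81} & $O^*(2^{0.25n})$\\
Nederlof and W\k{e}grzycki~\cite{NW21} & $O^*(2^{0.249999n})$\\
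Belova, Chukhin, Kulikov, and Mihajlin~\cite{BCKM24} & $O^*(2^{0.246n})$\\
OpenAI~\cite{OAI-space} & $O^*(2^{0.199n})$\\
This paper & $O^*(2^{0.18n})$\\
\hline
\end{tabular}
\end{center}
All but the first are randomized. The bound of~\cite{OAI-space}, stated in its abstract as $O(2^{n/5})$, is the best previous one that we know of. When more time is allowed, the space can be reduced by the dissection method of Dinur, Dunkelman, Keller, and Shamir~\cite{DDKS12}, which Austrin, Kaski, Koivisto, and M\"a\"att\"a~\cite{AKKM13} carried over to the worst case.

\subsection{New Results}

\begin{theorem}\label{thm:main}
\problem{Subset Sum} for $n$ integers with $n^{O(1)}$ bits can be solved by a Monte Carlo algorithm in time $O^*(2^{0.5n})$ and space $O^*(2^{0.18n})$. Both bounds hold on every execution. The algorithm rejects every no-instance and accepts every yes-instance with probability at least $2/3$.
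\end{theorem}

Applying the theorem to $\sigma'n/0.18$ of the variables, for each assignment to the others, gives a tradeoff.

\begin{corollary}
For every constant $0<\sigma'\le0.18$, \problem{Subset Sum} has a Monte Carlo algorithm with space $O^*(2^{\sigma'n})$ and time $O^*(2^{(1-25\sigma'/9)n})$.
\end{corollary}

We first recall the earlier algorithms, since we keep their outline. Nederlof and W\k{e}grzycki~\cite{NW21} write the solution as $x=y+y'$, where $y$ and $y'$ may overlap on a random block~$M$, the \emph{mixer}. If $M$ has many different subset sums, one of the many such representations survives a random constraint on the weight of~$y$ modulo a prime. Candidates for $y$ and $y'$ whose weights add up to~$t$ must then be tested for disjointness on~$M$. If $M$ has few subset sums, the instance can be compressed instead; this dichotomy goes back to~\cite{AKKN16}. Belova et al.~\cite{BCKM24} distribute the candidates into \emph{buckets} by a second prime and keep one bucket in memory at a time. The algorithm of~\cite{OAI-space} generates each bucket through a second level of representations, and stores a single record for all candidates that agree in weight and on~$M$. It switches to compression when the \emph{deficiency} of a random block, that is, its size minus the logarithm of the number of its subset sums, is large.

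In this outline, the second level produces pairs that do not add up to a valid candidate. Their number has to be offset by what the first level saves, and imperfect mixers make both quantities worse. We improve this balance in two ways.

\paragraph{A perfect mixer.}
A set is \emph{dissociated} if all its subset sums are different. The Sauer--Shelah lemma implies that a set has at least as many dissociated subsets as it has subset sums. Here is how this helps. Suppose that neither half of the input has a dissociated subset of size $0.14n$. Then each half has at most $2^{h(0.28)n/2}<2^{0.43n}$ subset sums, where $h$ is the binary entropy. So $2^{n/4}$ buckets with about $2^{0.18n}$ different sums each are enough, and we can afford the usual time $2^{n/4}$ to generate each of them. If instead a half has more than $2^{0.43n}$ sums, then dissociated subsets of size $0.14n$ are common enough to be found by sampling.

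On a dissociated mixer, two vectors whose difference is a nonzero $\{-1,0,1\}$-vector have different weights. Hence we may use the signed representations of~\cite{BCJ11} with no loss. We obtain $y$ from $x$ by flipping a few bits, and let $y'$ undo the flips.

\paragraph{Covering codes.}
Splitting the support of a vector of density~$\alpha$ into two halves creates invalid pairs. Their excess over the valid ones has exponent $2h(\alpha/2)-h(\alpha)-\alpha$ per coordinate. This is $0.123$ for $\alpha=0.5$, but only $0.073$ for $\alpha=0.4$. Any vector can be given density $0.4$ by measuring it relative to a suitable word of a random covering code, and the size of the code has exponent only $1-h(0.4)<0.03$ per coordinate. Moreover, the resulting support is a uniformly random set. Its deficiency is therefore at most a proportional share of the deficiency of the whole side, and the latter works in our favor by reducing the number of buckets.

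\medskip
The remaining ingredients are adapted from earlier work. We combine lists by the unbalanced joins of the dissection method~\cite{DDKS12,AKKM13}. Our test for whether $y+y'$ is a 0/1-vector is a variant of the covering arguments of~\cite{NW21}; related compatibility problems are treated in~\cite{RW26}, and signed representations are applied to worst-case \problem{Subset Sum} in~\cite{LY26}. Covering codes were used for satisfiability in~\cite{DGH02}. We prove everything that we need, apart from standard estimates and the two classical facts quoted in Section~\ref{sec:sets}.

\begin{openproblem}
Can \problem{Subset Sum} be solved in time $O^*(2^{n/2})$ and space $O^*(2^{n/6})$?
\end{openproblem}

\section{General Setting}

Throughout, $\sigma=0.18$ and $S=2^{\sigma n}$. All integers that occur have $n^{O(1)}$ bits.

\subsection{Modular Arithmetic and Prime Numbers}

We abbreviate $a\equiv b\pmod Q$ to $a\equiv_Qb$. Let $1=X_0\le X_1\le\dotsb\le X_e\le2^n$, where $e=O(1)$. A \emph{random chain} with targets $X_1,\dotsc,X_e$ is obtained by choosing independent uniformly random primes $\pi_i\in[X_i/X_{i-1},\,2X_i/X_{i-1}]$ and putting $Q_i=\pi_1\dotsm\pi_i$. Thus $Q_1\mid Q_2\mid\dotsb\mid Q_e$ and $Q_i=\Theta(X_i)$. A chain can be sampled in expected polynomial time. The next lemma is standard; see~\cite{AKKN16,NW21}.

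\begin{lemma}\label{lem:primes}
Let $Q_i$ be a member of a random chain.
\begin{enumerate}
\item[(a)] For a fixed integer $a\ne0$, we have $\Pr[Q_i\mid a]=O^*(1/X_i)$.
\item[(b)] A fixed set $V$ of $\Omega^*(X_i)$ integers occupies an $\Omega^*(1)$ fraction of the residues modulo $Q_i$ with probability at least $9/10$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $X\ge1$, the interval $[X,2X]$ contains $\Omega(X/\log(2X))$ primes, while $a$ has $n^{O(1)}$ prime divisors. Multiplying the probabilities that $\pi_1,\dotsc,\pi_i$ divide~$a$ gives~(a).

For~(b), let $n_v$ be the number of elements of $V$ with residue~$v$. By~(a), $\E\sum_vn_v^2\le|V|+O^*(|V|^2/X_i)=O^*(|V|^2/X_i)$. By Markov's inequality, the same bound holds for $\sum_vn_v^2$ with probability $9/10$. In that case, by the Cauchy--Schwarz inequality, at least $|V|^2/\sum_vn_v^2=\Omega^*(X_i)$ residues are occupied.
\end{proof}

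\subsection{Probability Amplification}

Our algorithm never accepts a no-instance. It is therefore enough to describe one \emph{run} that accepts a yes-instance with probability $\Omega^*(1)$, and to repeat it polynomially many times in the same space. To \emph{guess} an object means to choose it uniformly from polynomially many options. A constant number of guesses are all right with probability $\Omega^*(1)$.

\subsection{Growth Rate and Entropy}

The symbols $\Omega^*$ and $\Theta^*$ also suppress polynomial factors. The function $h(\rho)=-\rho\log_2\rho-(1-\rho)\log_2(1-\rho)$ is concave and increases on $[0,1/2]$. We have
\[
\frac{2^{a\,h(s/a)}}{a+1}\le\binom as\le2^{a\,h(s/a)},
\qquad\text{and}\qquad
\sum_{i\le s}\binom ai\le2^{a\,h(s/a)}\quad\text{for }s\le a/2.
\]

\subsection{Sets and Sums}\label{sec:sets}

The \emph{weight} of $y\in\Z^n$ is $w(y)=\sum_iw_iy_i$. A vector defined on a subset of $[n]=\{1,\dotsc,n\}$ is extended by zeros, and $y|_A$ is the restriction of $y$ to~$A$. For a 0/1-vector $\chi$, we write $\chi^X$ for $\chi$ with the bits in $X$ flipped.

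For $A\subseteq[n]$, let $\Sigma(A)=\{w(y)\colon y\in\{0,1\}^A\}$. As in~\cite{OAI-space}, the \emph{deficiency} of $A$ is
\[
d(A)=|A|-\log_2|\Sigma(A)|.
\]
Adding an index to $A$ multiplies $|\Sigma(A)|$ by a factor in $[1,2]$, so it increases $d(A)$ by an amount in $[0,1]$. The set $A$ is \emph{dissociated} if $d(A)=0$. Equivalently, $w(z)\ne0$ for every nonzero $z\in\{-1,0,1\}^A$.

We use two classical facts about a nonempty family $\cF\subseteq\{0,1\}^A$.
\begin{itemize}
\item \emph{The Sauer--Shelah lemma in Pajor's form}~\cite{Paj85}. At least $|\cF|$ sets $B\subseteq A$ are shattered by~$\cF$, meaning that $\{y|_B\colon y\in\cF\}=\{0,1\}^B$.
\item \emph{Han's inequality}~\cite{Han78}. If $y$ is uniform in $\cF$, then the average of the entropy $H(y|_D)$ over all $k$-element sets $D\subseteq A$ is at least $\frac k{|A|}\log_2|\cF|$.
\end{itemize}
The lexicographic argument below is the one used for sumsets by Gyarmati, Matolcsi, and Ruzsa~\cite{GMR10}.

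\begin{lemma}\label{lem:sums}
Let $A\subseteq[n]$ be nonempty.
\begin{enumerate}
\item[(a)] If $s\le|A|/2$ and $|A|-d(A)\ge|A|\,h(s/|A|)+1$, then a uniformly random subset of $A$ is dissociated and has at least $s$ elements with probability at least $2^{-d(A)-1}$.
\item[(b)] If $D$ is a uniformly random $k$-element subset of $A$, then $\E\,d(D)\le\frac k{|A|}\,d(A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $B\subseteq A$, let $\cF(B)$ contain, for each value in $\Sigma(B)$, the vector $y\in\{0,1\}^B$ of that weight with the smallest $\sum_i2^iy_i$. If $y\in\cF(A)$, then $y|_B\in\cF(B)$. Indeed, otherwise we could replace $y|_B$ by a smaller vector of the same weight, and this would make $y$ smaller.

Consequently, a set $B$ shattered by $\cF(A)$ has $\cF(B)=\{0,1\}^B$ and is dissociated. So $A$ has at least $|\Sigma(A)|=2^{|A|-d(A)}$ dissociated subsets. Under the assumption of~(a), at most half that many subsets of $A$ have fewer than $s$ elements. This proves~(a).

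For~(b), let $y$ be uniform in $\cF(A)$. Then $H(y|_D)\le\log_2|\cF(D)|=k-d(D)$ for every~$D$, and Han's inequality gives the claim.
\end{proof}

\subsection{Compatible Masks}

\begin{definition}
Let $M_L$ and $M_R$ be disjoint sets of size~$m$, and let $j\le m/2$. A \emph{left mask} is a vector on $M_L\sqcup M_R$ that has entries in $\{0,1\}$ on $M_L$, and entries in $\{-1,0,1\}$, exactly $j$ of them nonzero, on~$M_R$. A \emph{right mask} is defined with $M_L$ and $M_R$ exchanged. A left and a right mask are \emph{compatible} if their sum is a 0/1-vector.
\end{definition}

\begin{lemma}\label{lem:masks}
Let $N=\binom mj$ and suppose that $N2^j\le2^m$. After a randomized preprocessing in time $O^*(4^m)$, one can perform the following test in space $O^*(4^m)$, not counting its input. The test receives a set $\mathcal U$ of left masks and a set $\mathcal V$ of right masks, and it accepts only if they contain a compatible pair. Its expected time on a fixed input is $O^*((|\mathcal U|+|\mathcal V|)N2^{-j})$. For each fixed compatible pair, with probability $\Omega^*(1)$ the preprocessing makes the test accept all inputs containing that pair.
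\end{lemma}

We postpone the proof to Section~\ref{sec:masks}.

\section{Enumerating Residue Classes}

A \emph{list} is a multiset of vectors in $\Z^n$. Lists are not stored. They are given by short descriptions, which may contain random residues. In this section all moduli are fixed.

\begin{definition}
A \emph{$Q$-enumerator of cost $T$} for a random list $\cY$ is an algorithm that, given $u\in\Z_Q$, prints all $y\in\cY$ with $w(y)\equiv_Qu$, with their multiplicities. It must always work in space $O^*(S)$. Its expected time must be $O^*(T)$ when $u$ is uniform and independent of~$\cY$.
\end{definition}

Averaging over $u$ is what lets us make no assumption on how the weights are distributed among the residues. For lists $\cA$ and $\cB$, we define their \emph{join} by choosing a fresh uniform residue $r\in\Z_P$ and putting
\[
\cA\bowtie_P\cB=\{a+b\colon a\in\cA,\ b\in\cB,\ w(a)\equiv_Pr\},
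\]
with one copy for each pair $(a,b)$. For $P=1$, this is the full sum $\cA+\cB$.

\begin{lemma}\label{lem:join}
Let $P\mid C\mid Q$. Let $\cA$ be a fixed list of size $O^*(SC)$ and let $\cB$ be a random list. Suppose that they have $C$-enumerators of costs $T_A,T_B\ge1$. Then $\cA\bowtie_P\cB$ has expected size $|\cA|\,\E|\cB|/P$, and it has a $Q$-enumerator of cost
\[
\frac CP\,(T_A+T_B)+\frac{|\cA|\,\E|\cB|}{PQ}.
\]
\end{lemma}

\begin{proof}
Each pair is kept with probability $1/P$, which gives the expected size. On input~$u$, go through all $v\in\Z_C$ with $v\equiv_Pr$. Run the enumerator for $\cA$ on~$v$, pausing it after every $\lceil S\rceil$ vectors and at the end. At each pause, sort the collected vectors by weight modulo~$Q$ and run the enumerator for $\cB$ on $u-v$. For each $b$ that it prints, use binary search to find the collected vectors $a$ with $w(a)+w(b)\equiv_Qu$, and print the sums $a+b$. Then discard the collected vectors. Every required pair is met exactly once, and the space is $O^*(S)$.

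Each $v\in\Z_C$ is visited with probability $1/P$. Hence the calls for $\cA$ and the sorting take expected time $O^*(T_AC/P)$. If $\cA$ has $n_v$ members with residue~$v$, then a visit of $v$ makes at most $1+n_v/S$ calls for~$\cB$. For fixed $v$ and~$r$, the residue $u-v$ is uniform modulo~$C$ and independent of~$\cB$. So these calls take expected time
\[
\frac1P\sum_{v\in\Z_C}\Bigl(1+\frac{n_v}S\Bigr)O^*(T_B)=O^*\Bigl(\frac CP\,T_B\Bigr).
\]
Finally, the expected number of printed vectors is the expected size of the join divided by~$Q$.
\end{proof}

We nest this construction a constant number of times, starting from the following lists. A \emph{box} is specified by $O(1)$ disjoint blocks of coordinates; its members vanish outside the blocks. Each coordinate in a block has a default value and one or two further values, their number being the same throughout the block. In each block, the number of coordinates with a non-default value is either prescribed or left free. The box consists of all vectors obeying these rules. It can be listed with polynomial delay in polynomial space.

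\begin{lemma}\label{lem:split}
Every box $\cY$ is a union of polynomially many sums $\cY_1+\cY_2$, called its \emph{splits}. Here $\cY_1$ and $\cY_2$ are boxes of size at most $2n\sqrt{|\cY|}$ on disjoint subsets of the coordinates of~$\cY$. The splits can be found in polynomial time.
\end{lemma}

\begin{proof}
Take $y\in\cY$ and $0\le i\le n$. Cut every block into its part inside $[i]$ and its part outside~$[i]$. If the block has a prescribed count, prescribe on each part the count that $y$ has there. This gives boxes $\cY_1$ inside $[i]$ and $\cY_2$ outside $[i]$ with $y\in\cY_1+\cY_2\subseteq\cY$ and $|\cY_1||\cY_2|\le|\cY|$. As $i$ goes from $0$ to~$n$, the size of $\cY_1$ goes from $1$ to $|\cY|$, growing by a factor of at most $2n$ per step. The first $i$ with $|\cY_1|\ge\sqrt{|\cY|}$ gives the required sizes. The pair is determined by $i$ and $O(1)$ counts, so all such pairs can be tried.
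\end{proof}

Part~(b) of the next lemma is a modular form of the Schroeppel--Shamir algorithm, as in~\cite{HGJ10,BCKM24}.

\begin{lemma}\label{lem:box}
Let $\cY$ be a box of size $O^*(Y)$.
\begin{enumerate}
\item[(a)] If $Y\le S^2$, then $\cY$ has a $Q$-enumerator of cost $\sqrt Y+Y/Q$ for every~$Q$.
\item[(b)] If $Y\le2^{n/2}$ and $Q$ has a given divisor $C=\Theta(2^{0.07n})$, then $\cY$ has a $Q$-enumerator of cost $CY^{1/4}+\sqrt Y+Y/Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Handle the splits one after another, printing a vector only for the first split that contains it. For~(a), list the two halves of a split directly and apply Lemma~\ref{lem:join} with $P=C=1$. For~(b), the halves have size $O^*(2^{n/4})=O^*(SC)$. By~(a), they have $C$-enumerators of cost $Y^{1/4}+\sqrt Y/C$. Apply Lemma~\ref{lem:join} with $P=1$.
\end{proof}

\section{Improved Space Upper Bound for Subset Sum}

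\subsection{Algorithm}\label{sec:algorithm}

By adding $O(1)$ zeros to the input, we may assume that $8000$ divides~$n$. We also assume that $n$ is large, since small instances can be solved by exhaustive search.

\paragraph{The partition.}
We begin by finding a dissociated mixer that is large, unless the rest of the instance makes up for it with a large deficiency.

\begin{lemma}\label{lem:partition}
There is a randomized procedure with time $O^*(2^{n/4})$ and space $O^*(S)$ that either fails or returns a number $g$ and a partition $[n]=L\sqcup M_L\sqcup M_R\sqcup R$ with the following properties. The set $M=M_L\sqcup M_R$ is dissociated, $|M_L|=|M_R|=\mu n$, $|L|=|R|=\ell n$ with $\ell=1/2-\mu$, and the outcome has one of three types:
\[
\text{A: }\ \mu=0,\ g=0.07;\qquad
\text{B: }\ \mu=0.07,\ 0.0136\le g\le0.07;\qquad
\text{C: }\ \mu=0.085,\ 0\le g\le0.07.
\]
With probability $\Omega^*(1)$, it returns an outcome that is \emph{accurate}. This means that $d(L),d(R)\ge gn$ and, for types B and C, also $d(L),d(R)\le gn+2$.
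\end{lemma}

\begin{proof}
Start with $M=\emptyset$ and repeat the following round. Arrange $[n]\setminus M$ in a cycle, and consider its partitions into two arcs $L,R$ of equal length. Rotating the arcs by one position changes $d(L)-d(R)$ by at most~$2$, and half a turn reverses its sign. So some position has $|d(L)-d(R)|\le1$. Guess such a position and the integer $gn=\lfloor\min\{d(L),d(R)\}\rfloor$. If the guesses are right, then $gn\le d(L),d(R)\le gn+2$. Now apply the first rule that fits.
\begin{enumerate}
\item If $g\ge0.07$, distribute $M$ evenly between $L$ and~$R$, which does not decrease their deficiencies. Return type~A with $g=0.07$.
\item If $|M|=0.17n$, cut $M$ into two halves and return type~C.
\item If $|M|=0.14n$ and $g\ge0.0136$, cut $M$ into two halves and return type~B.
\item Otherwise, let $s=0.14n$ if $M$ is empty and $s=0.17n$ if it is not. Sample $2^{0.07n+3}$ uniform subsets of~$L$. For each one with at least $s$ elements, test whether its first $s$ elements are dissociated by sorting their $2^s$ subset sums. If some test succeeds, these $s$ elements become the new~$M$. If none does, fail.
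\end{enumerate}
There are at most three rounds, each with time $O^*(2^{0.24n})$ and space $O^*(2^{0.17n})$.

It remains to show that rule~4 succeeds with constant probability when the guesses are right. If $M$ is empty, then $|L|-d(L)\ge0.43n-2$, while $|L|\,h(s/|L|)=0.5\,h(0.28)\,n<0.428n$. If $|M|=0.14n$, then $|L|-d(L)\ge0.4164n-2$, while $|L|\,h(s/|L|)=0.43\,h(17/43)\,n<0.41632n$. In both cases Lemma~\ref{lem:sums}(a) applies, and each sample succeeds with probability at least $2^{-0.07n-3}$.
\end{proof}

From now on, the partition and $g$ are fixed. The algorithm has three more parameters, $\zeta$, $\alpha$, and~$\kappa$. They are chosen in Section~\ref{sec:parameters}, and Lemma~\ref{lem:parameters} lists the inequalities \eqref{p1}--\eqref{p4} that they satisfy. Put $m=\mu n$, $j=\zeta m$, $N=\binom mj$, $\delta=g/\ell$, and
\begin{equation}\label{eq:tau}
\tau=\sigma+g+\mu\bigl(h(\zeta)-\zeta\bigr),\qquad
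c=\tfrac12-2\sigma-g+\mu\bigl(h(\zeta)+\zeta\bigr).
\end{equation}
We will have about $2^{(1/2-\tau)n}$ buckets and spend time $2^{\tau n}$ on each. For type~A we have $m=j=0$, $N=1$, $\tau=1/4$, and $c=0.07$, and the parameters $\alpha,\kappa$ are not used.

\paragraph{Left and right vectors.}
A \emph{left vector} is a vector $y$ that is 0/1 on~$L$, vanishes on~$R$, and is a left mask on~$M$. Its \emph{signature} is the pair $(w(y),y|_M)$. Right vectors and their signatures are defined symmetrically. If a left and a right vector have compatible masks and their weights add up to~$t$, then their sum is a solution. Thus the signatures are all that we need to store.

\paragraph{The moduli.}
Choose a uniformly random prime $p$ between $2^{2\mu h(\zeta)n}$ and twice that number, so that $p=\Theta^*(N^2)$. Choose a uniform $r\in\Z_p$. Independently, choose a random chain whose members, listed with their targets, are
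\[
q\colon 2^{(1/2-\tau)n},\qquad
C_1\colon 2^{cn},\qquad
P_1\colon 2^{(1-\delta)\alpha\kappa n},\qquad
C_2\colon 2^{0.07n},\qquad
P_2\colon 2^{j}.
\]
For type~A, only $q$ and $C_2$ are needed. For the other types, \eqref{p1} ensures that the targets are ordered so that $P_2\mid C_2\mid C_1\mid q$ and $P_1\mid C_1$. Put $Q=pq$. By~\eqref{eq:tau}, $Q=\Theta(2^{(\sigma+c)n})$.

\paragraph{The lists.}
We describe a random list $\cG_L$ that is likely to contain any given left vector. A list $\cG_R$ for the right vectors is built symmetrically, with the same moduli and with all other choices independent. For type~A, let $\cG_L=\{0,1\}^L$. For types B and C, proceed as follows.

Choose a uniformly random $K\subseteq L$ of size $\lfloor\kappa n\rfloor$, and let $k=\lfloor\alpha|K|\rfloor$. Choose
\[
\Bigl\lceil2^{|K|}\Big/\tbinom{|K|}k\Bigr\rceil=O^*\bigl(2^{(1-h(\alpha))\kappa n}\bigr)
\]
independent uniform \emph{centers} $\chi\in\{0,1\}^K$. Guess an integer $k_1\in[k/2,3k/4]$. Partition $(L\setminus K)\cup M_L$ into $F_1$ and $F_2$ so that
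\begin{equation}\label{eq:balance}
\binom{|K|}{k_1}\,2^{|F_1|}=\Theta^*\bigl(2^{(\sigma+c)n}\bigr).
\end{equation}
This is possible by~\eqref{p2}: the left side is at most $2^{\kappa h(3\alpha/4)n}$ when $F_1$ is empty, and it is $\Omega^*(2^{(1/2-\kappa+\kappa h(\alpha/2))n})$ when $F_2$ is empty. For each center~$\chi$, define the boxes
\begin{align*}
\cA&=\{\chi^X\colon X\subseteq K,\ |X|=k_1\}+\{0,1\}^{F_1},\\
\cB&=\{\chi^X-\chi\colon X\subseteq K,\ |X|=k-k_1\}+\{0,1\}^{F_2},\\
\cZ&=\{z\in\{-1,0,1\}^{M_R}\colon z\text{ has exactly }j/2\text{ nonzero entries}\}.
\end{align*}
Guess a split $\cB_1+\cB_2$ of~$\cB$ (Lemma~\ref{lem:split}), and put
\[
\cH=(\cB_1+\cZ)\bowtie_{P_2}(\cB_2+\cZ),\qquad
\cG_\chi=\cA\bowtie_{P_1}\cH.
\]
The list $\cG_L$ is the concatenation of the lists $\cG_\chi$ over all centers. It may contain repetitions, and members that are not left vectors. Its $Q$-enumerator is constructed in Lemma~\ref{lem:cost}.

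\medskip
We can now state one run of the algorithm. Here $\Lambda$ is a sufficiently large polynomial in~$n$.

\begin{center}
\fbox{\begin{minipage}{0.93\textwidth}
\textbf{Algorithm 1 (one run).} Reject if the partition step fails or if the run exceeds $\Lambda2^{n/2}$ steps.
\begin{enumerate}
\item Compute the partition and $g$ by Lemma~\ref{lem:partition}.
\item Choose $p$, $r$, the chain, and the descriptions of $\cG_L$ and $\cG_R$. Perform the preprocessing of Lemma~\ref{lem:masks}.
\item For each \emph{bucket} $u\in\Z_Q$ with $u\equiv_pr$:
\begin{enumerate}
\item Enumerate the members of $\cG_L$ of weight $u$ modulo~$Q$. Store the different signatures of those that are left vectors in a search tree. Do the same in a second tree for $\cG_R$, weight $t-u$, and right vectors. As soon as a tree exceeds $\Lambda S$ entries, abandon this bucket.
\item For each integer $a$ such that weight $a$ occurs in the first tree and weight $t-a$ occurs in the second, apply the test of Lemma~\ref{lem:masks} to the two corresponding sets of masks. Accept if the test accepts.
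\item Free both trees.
\end{enumerate}
\item Reject.
\end{enumerate}
\end{minipage}}
\end{center}

\subsection{Correctness}

The algorithm accepts only after meeting a left and a right vector whose sum is a solution. So it rejects every no-instance. In the rest of the analysis we fix a solution~$x$ and an accurate outcome of Lemma~\ref{lem:partition}. The \emph{unrestricted run} is Algorithm~1 without the two limits that involve~$\Lambda$, continued through all buckets even after it accepts.

\begin{lemma}\label{lem:survive}
Let $y$ be a fixed left vector and $y'$ a fixed right vector. Then $y\in\cG_L$ and $y'\in\cG_R$ with probability $\Omega^*(1)$ over the chain and the descriptions of the lists.
\end{lemma}

\begin{proof}
For type~A there is nothing to prove. For the other types we expose the random choices in three stages.

\emph{The set $K$, the centers, and $k_1$.} With probability at least $1-1/e$, whatever $K$ is, some center differs from $y|_K$ in exactly $k$ positions. Let $\chi$ be the first such center and $D$ the set of these positions. Conditioned on its existence, $D$ is a uniformly random $k$-element subset of~$L$. Since $d(L)\le\delta|L|+2$, Lemma~\ref{lem:sums}(b) gives $\E\,d(D)\le\delta k+2$. By Markov's inequality, $d(D)\le\delta k+3$ with probability at least $1/(\delta k+3)$. Assume that this happens.

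As $X$ ranges over the subsets of~$D$, the vector $\chi^X$ takes all 0/1 patterns on $D$ and is constant elsewhere. So $w(\chi^X)$ takes $|\Sigma(D)|\ge2^{(1-\delta)k-3}$ values. For some~$i$, the sets $X$ of size $i$ alone give at least $2^{(1-\delta)k-3}/(k+1)$ values. The sum $w(\chi^X)+w(\chi^{D\setminus X})$ does not depend on~$X$, so we may take $i\ge k/2$. We also have $i\le3k/4$, because otherwise $\binom ki\le2^{h(1/4)k}<2^{0.812k}$, whereas $\delta\le0.17$ and $k=\Omega(n)$. Assume that the guess $k_1$ equals~$i$.

For $X\subseteq D$ with $|X|=k_1$, we have
\[
y=a_X+b_X+z,\qquad
a_X=\chi^X+y|_{F_1}\in\cA,\qquad
b_X=(\chi^{D\setminus X}-\chi)+y|_{F_2}\in\cB,\qquad
z=y|_{M_R}.
\]
The set $V_1$ of the weights $w(a_X)$ has size $\Omega^*(2^{(1-\delta)\alpha\kappa n})$. Let $V_2$ be the set of weights of the restrictions $z'$ of $z$ to $j/2$ of its $j$ nonzero coordinates. Two such restrictions differ by a $\{-1,0,1\}$-vector, and $M$ is dissociated. Hence $|V_2|=\binom j{j/2}=\Omega^*(2^j)$.

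The same argument applies independently to~$y'$ and gives sets $V_1'$ and~$V_2'$. Everything assumed so far holds with probability $\Omega^*(1)$ and does not involve the chain.

\emph{The chain.} By Lemma~\ref{lem:primes}(b) and a union bound, the following holds with probability at least $6/10$. Each of $V_1,V_1'$ occupies an $\Omega^*(1)$ fraction of $\Z_{P_1}$, and each of $V_2,V_2'$ occupies an $\Omega^*(1)$ fraction of $\Z_{P_2}$.

\emph{The residues and the split.} With probability $\Omega^*(1)$, the residue of the outer join in $\cG_\chi$ equals $w(a_X)\bmod P_1$ for some~$X$. Fix this~$X$. With probability $\Omega^*(1)$, the guessed split contains~$b_X$, say $b_X=b_1+b_2$. With probability $\Omega^*(1)$, the residue of the join in $\cH$ equals $w(b_1+z')\bmod P_2$ for some restriction~$z'$, since these weights form a translate of~$V_2$. Both $z'$ and $z-z'$ lie in~$\cZ$. So $b_X+z=(b_1+z')+(b_2+z-z')\in\cH$, and therefore $y\in\cG_\chi$. The corresponding choices for $y'$ are independent of these.
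\end{proof}

Next we represent the solution. For $j$-element sets $T_L\subseteq M_L$ and $T_R\subseteq M_R$, define $y$ by
\[
y_i=\begin{cases}
x_i,& i\in L\cup(M_L\setminus T_L),\\
1-x_i,& i\in T_L,\\
2x_i-1,& i\in T_R,\\
0,&\text{otherwise.}
\end{cases}
\]
Then $y$ is a left vector and $x-y$ is a right vector. Any two of these $N^2$ vectors $y$ differ by a nonzero element of $\{-1,0,1\}^M$, so they have different weights. If one of them satisfies $w(y)\equiv_pr$, call the first such vector~$y^*$, and call $w(y^*)\bmod Q$ the \emph{good bucket}. Note that $y^*$ depends only on $p$ and~$r$.

\begin{lemma}\label{lem:success}
With probability $\Omega^*(1)$, the good bucket exists and the unrestricted run accepts in it.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:primes}(b), applied to the one-term chain~$p$, the vector $y^*$ exists with probability $\Omega^*(1)$. Condition on $p$ and~$r$. By Lemma~\ref{lem:survive}, with probability $\Omega^*(1)$ we have $y^*\in\cG_L$ and $x-y^*\in\cG_R$. Then both signatures are stored in the good bucket. Their weights add up to~$t$ and their masks are compatible. By Lemma~\ref{lem:masks}, the test detects this pair with probability $\Omega^*(1)$, independently of the other choices.
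\end{proof}

\subsection{Setting the Parameters}\label{sec:parameters}

For type~A let $\zeta=0$. For the other two types, choose
\begin{center}
\begin{tabular}{cccccc}
\hline
Type & $\mu$ & $\ell$ & $\zeta$ & $\alpha$ & $\kappa$\\
\hline
B & $0.07$ & $0.43$ & $0.2$ & $0.4$ & $0.485/(1+5.5\delta)$\\
C & $0.085$ & $0.415$ & $0.15$ & $0.44$ & $0.415/(1+5\delta)$\\
\hline
\end{tabular}
\end{center}
In all cases $m$ and $j/2$ are integers. Also $h(\zeta)+\zeta<1$, so $N2^j\le2^m$, as Lemma~\ref{lem:masks} requires. Define
\[
\nu=(1-\delta)\alpha\kappa-(1-h(\alpha))\kappa.
\]
This is the exponent of $P_1$ minus the exponent of the number of centers.

\begin{lemma}\label{lem:parameters}
For types B and C, we have $\delta\le0.17$, $\kappa\le\ell$, $\zeta\mu\le0.014$, and
\begin{gather}
0.2045\le c+g\le0.2046,\qquad \tau-g\le0.22,\qquad g+\alpha\kappa\le0.183,\tag{P1}\label{p1}\\
\kappa\,h(3\alpha/4)\le\sigma+c\le\tfrac12-\kappa\bigl(1-h(\alpha/2)\bigr),\tag{P2}\label{p2}\\
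\bigl(2h(\alpha/2)-h(\alpha)-\alpha+\alpha\delta\bigr)\kappa\le2\mu\bigl(h(\zeta)-h(\zeta/2)\bigr),\tag{P3}\label{p3}\\
\tau+\nu\ge\max\bigl\{c+\sigma,\ (3c+\sigma)/2,\ 2c-\zeta\mu\bigr\}.\tag{P4}\label{p4}
\end{gather}
\end{lemma}

The verification is in Section~\ref{sec:substitution}. Condition~\eqref{p1} gives $\zeta\mu<0.07<c<1/2-\tau$ and $\alpha\kappa<c$, which is the order of the targets used above. Condition~\eqref{p3} says that the first level saves enough to pay for the invalid vectors in the lists. Condition~\eqref{p4} says that $\cA$ and $\cH$ can be enumerated fast enough.

\subsection{Time Complexity}

\begin{lemma}\label{lem:cost}
For every choice of the moduli, the lists $\cG_L$ and $\cG_R$ have $Q$-enumerators of cost $2^{\tau n}$.
\end{lemma}

\begin{proof}
For type~A, we have $Q=\Theta(2^{n/4})$. Lemma~\ref{lem:box}(b) with $Y=2^{n/2}$ gives cost $O(2^{0.195n}+2^{n/4})$, as required.

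For types B and C, fix $K$, the centers, and all guesses, so that only the residues of the joins are random. Consider one center and let $\theta=\tau+\nu-c$. Then \eqref{p4} is equivalent to
\begin{equation}\label{eq:theta}
\theta\ge\sigma,\qquad \theta\ge(\sigma+c)/2,\qquad \theta\ge(\tau+\nu-\zeta\mu)/2.
\end{equation}

\emph{The box $\cA$.} By~\eqref{eq:balance}, $|\cA|=\Theta^*(2^{(\sigma+c)n})=\Theta^*(SC_1)$, and $\sigma+c<0.385$ by~\eqref{p1}. By Lemma~\ref{lem:box}(b), $\cA$ has a $C_1$-enumerator of cost
\[
2^{(0.07+0.385/4)n}+2^{(\sigma+c)n/2}+S=O(2^{\theta n}).
\]

\emph{The list $\cH$.} By the concavity of~$h$, we have $\binom{|K|}{k_1}\binom{|K|}{k-k_1}\le2^{2\kappa h(\alpha/2)n}$. Hence $|\cA||\cB||\cZ|^2=O^*(2^{\lambda n})$, where
\[
\lambda=\tfrac12-\kappa+2\kappa h(\alpha/2)+\mu\bigl(2h(\zeta/2)+\zeta\bigr).
\]
By~\eqref{eq:tau}, $\sigma+c+\tau=1/2+2\mu h(\zeta)$. So \eqref{p3} is exactly the inequality $\lambda\le\sigma+c+\tau+\nu+\zeta\mu$. Dividing by $|\cA|$, we get
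\[
|\cB||\cZ|^2=O^*(Y^2),\qquad\text{where }Y=2^{(\tau+\nu+\zeta\mu)n/2}.
\]
Thus each of the boxes $\cB_1+\cZ$ and $\cB_2+\cZ$ has size $O^*(Y)$. Since $\nu\le\alpha\kappa$, condition~\eqref{p1} gives $\tau+\nu+\zeta\mu\le0.22+0.183+0.014$, and so $Y\le2^{0.21n}$. In particular, $Y\le S^2$ and $Y\le SC_2$.

By Lemma~\ref{lem:box}(a), the two boxes have $C_2$-enumerators of cost $\sqrt Y+Y/C_2$. By Lemma~\ref{lem:join}, $\E|\cH|=O^*(Y^2/P_2)=O^*(2^{(\tau+\nu)n})$, and $\cH$ has a $C_1$-enumerator of cost
\[
\frac{C_2\sqrt Y}{P_2}+\frac Y{P_2}+\frac{Y^2}{P_2C_1}.
\]
The exponents of the three terms are at most $0.175$, $(\tau+\nu-\zeta\mu)/2$, and~$\theta$, respectively. By~\eqref{eq:theta}, the cost is $O(2^{\theta n})$.

\emph{The list $\cG_\chi$.} Apply Lemma~\ref{lem:join} with $P_1\mid C_1\mid Q$. As $|\cA|=O^*(Q)$, we get a $Q$-enumerator of cost
\[
\frac{C_1}{P_1}\,2^{\theta n}+\frac{|\cA|\,\E|\cH|}{P_1Q}=O^*\Bigl(\frac{2^{(\tau+\nu)n}}{P_1}\Bigr).
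\]
Run these enumerators one after another for the $O^*(2^{(1-h(\alpha))\kappa n})$ centers. By the definition of~$\nu$, the total cost is $O^*(2^{\tau n})$.
\end{proof}

A left signature is determined by the mask and by $w(y|_L)$. There are $2^mN2^j$ left masks, and $d(L)\ge gn$. So the number of left signatures is at most
\begin{equation}\label{eq:signatures}
W=2^{(1/2-g)n}N2^j,
\end{equation}
and the same bound holds on the right.

\begin{lemma}\label{lem:time}
The expected time of the unrestricted run is $O^*(2^{n/2})$.
\end{lemma}

\begin{proof}
Steps 1 and~2 take expected time $O^*(2^{n/4})$. Fix the moduli. Since $r$ is uniform, each $u\in\Z_Q$ is visited with probability $1/p$, independently of the lists. By Lemma~\ref{lem:cost}, the calls to the enumerators take expected time $O^*((Q/p)2^{\tau n})=O^*(2^{n/2})$ in total. This also covers the work on the search trees.

A left signature is passed to the test at most once, and only if its weight is $r$ modulo~$p$. The same holds on the right with $t-r$. So the expected total size of the inputs to the test is at most $2W/p$. These inputs are independent of the preprocessing. By Lemma~\ref{lem:masks} and~\eqref{eq:signatures}, the tests take expected time
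\[
O^*\Bigl(\frac Wp\cdot N2^{-j}\Bigr)=O^*\bigl(2^{(1/2-g)n}\bigr).\qedhere
\]
\end{proof}

\subsection{Space Complexity}

The partition step and the enumerators use space $O^*(S)$. The descriptions of the lists take polynomial space per center, and there are $O^*(2^{0.013n})$ centers. The test uses space $O^*(4^m)=O^*(2^{0.17n})$, and each search tree is limited to about $\Lambda S$ entries. None of this depends on the accuracy of the partition. Hence Algorithm~1 always works in space $O^*(S)$. We must still show that the limit on the trees is unlikely to affect the good bucket.

\begin{lemma}\label{lem:space}
In the unrestricted run, the expected number of signatures stored for the good bucket is $O^*(S)$. We count this number as zero if there is no good bucket.
\end{lemma}

\begin{proof}
We count all left signatures whose weight is $w(y^*)$ modulo~$Q$. The right side is symmetric.

Signatures of weight exactly $w(y^*)$ differ in their masks, so there are at most $2^mN2^j\le4^m\le S$ of them. For the others, condition on $p$ and~$r$. This fixes $y^*$ and the set of signatures of weight $r$ modulo~$p$. A signature in this set with a weight other than $w(y^*)$ enters the good bucket only if $q$ divides the difference of the two weights. By Lemma~\ref{lem:primes}(a), this has probability $O^*(2^{-(1/2-\tau)n})$. On average over $p$ and~$r$, the set has $O^*(W/N^2)$ elements. So the expected number of these signatures is
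\[
O^*\bigl(2^{(1/2-g)n}\,2^jN^{-1}\,2^{-(1/2-\tau)n}\bigr)
=O^*\bigl(2^{(\tau-g-\mu(h(\zeta)-\zeta))n}\bigr)=O^*(S).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A run always stays within the claimed time and space, and it never accepts a no-instance. Consider a yes-instance and condition on an accurate partition. Let $\varepsilon=\Omega^*(1)$ be the lower bound from Lemma~\ref{lem:success}. It does not depend on~$\Lambda$.

By Lemmas \ref{lem:time} and~\ref{lem:space} and Markov's inequality, we can choose the polynomial $\Lambda$ so that each of the following has probability at most $\varepsilon/4$: the unrestricted run takes more than $\Lambda2^{n/2}$ steps; it stores more than $\Lambda S$ signatures for the good bucket. Abandoning other buckets only saves time. Hence Algorithm~1 accepts with conditional probability at least $\varepsilon/2$. The partition is accurate with probability $\Omega^*(1)$, so polynomially many independent runs accept with probability at least $2/3$.
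\end{proof}

It remains to prove Lemmas \ref{lem:parameters} and~\ref{lem:masks}.

\subsection{Parameter Substitution}\label{sec:substitution}

The following values are correct to within $10^{-6}$. The last two were used in Lemma~\ref{lem:partition}.
\[
\begin{array}{llll}
h(0.075)=0.384312,& h(0.1)=0.468996,& h(0.15)=0.609840,& h(0.2)=0.721928,\\
h(0.22)=0.760168,& h(0.3)=0.881291,& h(0.33)=0.914926,& h(0.4)=0.970951,\\
h(0.44)=0.989588,& h(0.28)=0.855451,& h(17/43)=0.968165.&
\end{array}
\]

\begin{proof}[Proof of Lemma~\ref{lem:parameters}]
In both types, $\delta\le0.07/0.415<0.17$ and $\zeta\mu\le0.014$. Substituting~\eqref{eq:tau} turns \eqref{p4} into
\begin{equation}\label{eq:nu}
\nu\ge\max\Bigl\{0.14+2\mu\zeta-2g,\quad 0.12+\tfrac\mu2\bigl(h(\zeta)+5\zeta\bigr)-2.5g,\quad 0.1+\mu\bigl(h(\zeta)+2\zeta\bigr)-3g\Bigr\}.
\end{equation}

\emph{Type B.} Here $g=0.43\delta\in[0.0136,0.07]$. Hence $\delta\ge0.03162$ and $\kappa\le0.4132<\ell$. We have $c+g=0.20453\ldots$ and $\tau-g=0.21653\ldots$ The function $\kappa+2.5g$ is convex in~$\delta$, and at the two ends of the range it equals $0.4471\ldots$ and $0.4308\ldots$ So $\kappa\le0.448-2.5g$. This gives $g+\alpha\kappa\le0.1792$, which completes~\eqref{p1}.

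For~\eqref{p2}, note that $0.3845-g\le\sigma+c\le0.3846$, while
\[
\kappa\,h(0.3)\le0.3949-2.2g\le0.3845-g
\qquad\text{and}\qquad
\tfrac12-0.2781\cdot0.4132>0.385.
\]
The left side of~\eqref{p3} is at most $(0.07291+0.4\delta)\kappa\le0.07291\cdot0.485<0.0354$, and its right side is $0.03541\ldots$

The three terms in~\eqref{eq:nu} are at most $0.168-2g$, $0.1803-2.5g$, and $0.1786-3g$, so the third can be dropped. Since $(1+5.5\delta)\nu\ge0.1799-0.194\delta$, it is enough to check that
\begin{align*}
0.1799-0.194\delta-(1+5.5\delta)(0.168-0.86\delta)&=4.73\delta^2-0.258\delta+0.0119\ge0,\\
0.1799-0.194\delta-(1+5.5\delta)(0.1803-1.075\delta)&=5.9125\delta^2-0.11065\delta-0.0004\ge0.
\end{align*}
The first polynomial has a negative discriminant. The second is positive at $\delta=0.03$ and increases from there on.

\emph{Type C.} Here $g=0.415\delta$, $c+g=0.20458\ldots$, and $\tau-g=0.21908\ldots$ For $0\le\delta\le0.2$ we have $1/(1+5\delta)\le1-2.5\delta$, so $\kappa\le0.415-2.5g$. This gives $\kappa\le\ell$ and $g+\alpha\kappa\le0.1826$, which completes~\eqref{p1}.

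For~\eqref{p2}, we have
\[
\kappa\,h(0.33)\le0.3798-2.2g\le0.3845-g
\qquad\text{and}\qquad
\tfrac12-0.24\cdot0.415>0.4.
\]
The left side of~\eqref{p3} is at most $(0.0908+0.44\delta)\kappa\le0.0908\cdot0.415<0.0377$, and its right side is $0.0383\ldots$

The three terms in~\eqref{eq:nu} are at most $0.1655-2g$, $0.1778-2.5g$, and $0.1774-3g$, so again the third can be dropped. Since $(1+5\delta)\nu\ge0.1782-0.1826\delta$, it is enough to check that
\begin{align*}
0.1782-0.1826\delta-(1+5\delta)(0.1655-0.83\delta)&=4.15\delta^2-0.1801\delta+0.0127\ge0,\\
0.1782-0.1826\delta-(1+5\delta)(0.1778-1.0375\delta)&=5.1875\delta^2-0.0341\delta+0.0004\ge0.
\end{align*}
Both polynomials have negative discriminants.
\end{proof}

\subsection{Algorithm for Compatible Masks}\label{sec:masks}

\begin{proof}[Proof of Lemma~\ref{lem:masks}]
First consider one block $B\in\{M_L,M_R\}$. On this block, one of the two masks is \emph{dense}, that is, a vector $y\in\{0,1\}^B$. The other is \emph{sparse}, that is, a vector $z\in\{-1,0,1\}^B$ with $j$ nonzero entries.

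A \emph{template} is a pair $(Z,\phi)$, where $Z\subseteq B$, $|Z|=2j$, and $\phi\in\{0,1\}^Z$. A dense vector $y$ \emph{fits} it if $y|_Z=\phi$. A sparse vector $z$ fits it if $Z$ contains the support of $z$ and $\phi+z$ is a 0/1-vector. If both fit, then $y+z$ is a 0/1-vector.

For a uniformly random template, $Z$ contains a given $j$-element set with probability $\binom{m-j}j/\binom m{2j}=\binom{2j}j/N$. This gives three probabilities.
\begin{itemize}
\item A dense vector fits with probability $4^{-j}$.
\item A sparse vector fits with probability $\binom{2j}j2^{-j}/N\le2^j/N$.
\item If $y+z$ is a 0/1-vector, then both $y$ and $z$ fit with probability $\binom{2j}j4^{-j}/N\ge\frac1{(2j+1)N}$.
\end{itemize}

In the preprocessing, sample $N$ independent templates for each of the two blocks. For every dense or sparse vector on a block, store the list of the sampled templates that it fits. This takes time and space $O^*((2^m+N2^j)N)=O^*(4^m)$.

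A mask fits a pair of templates, one from each block, if both of its parts fit. The test inserts into a search tree all pairs that are fitted by some mask of~$\mathcal U$. It then looks up all pairs fitted by each mask of~$\mathcal V$, and accepts if one is found. The tree has at most $N^2\le4^m$ entries, and a hit certifies a compatible pair.

Every mask is dense on one block and sparse on the other, and the two samples are independent. So a fixed mask fits at most $N4^{-j}\cdot2^j=N2^{-j}$ pairs in expectation. These pairs are read from the stored lists, and $N2^{-j}\ge1$ because $j\le m/2$. This gives the time bound.

Finally, fix a compatible pair of masks. On each block, some sampled template is fitted by both masks with probability $\Omega(1/(2j+1))$. With probability $\Omega^*(1)$ this happens on both blocks, and then the test accepts every input that contains the pair.
\end{proof}

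\end{document}
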